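\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Hom}{\mathrm{Hom}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Curved Analogues of Invariant Differential Pairings\\ in Conformal Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly which conformally invariant multilinear differential operators on flat space extend to all conformal manifolds. The result covers every dimension $n\ge3$, all irreducible tensor and spinor bundles, all weights and orders, and any number of arguments. There is a single obstruction. It can be non-zero only when $n$ is even and every argument, as well as the formal dual of the target, lies in the first bundle of a BGG sequence. In that case it is an explicit linear condition on finitely many residues. Invariants of the linearized theory that have positive degree in the curvature are never obstructed. The classification of natural conformally invariant operators, curvature terms included, is thereby reduced to the flat model. We count these operators in every curvature degree at least three, and we count the scalar conformal invariants of weight $-n$.
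\end{abstract}

\section*{Notation used throughout}
\begin{enumerate}
\item $n\ge 3$: the dimension. Manifolds are Riemannian, oriented and, where needed, spin. Bundles are complex.
\item $\g=\mathfrak{so}_{n+2}\C=\g_{-1}\oplus\g_0\oplus\g_1$, with grading element $E$. We put $\p=\g_0\oplus\g_1$ and $\p_-=\g_0\oplus\g_{-1}$.
\item $U_\lambda$: the finite dimensional irreducible $\g_0$-module of highest weight $\lambda$. For a $\g_0$-module $W$ we put $W_\lambda=\Hom_{\g_0}(U_\lambda,W)$.
\item $V_\lambda$: the bundle with fibre $U_\lambda^*$. For the densities $\E[w]$ one has $\lambda(E)=w$.
\item $\lambda^\dagger$: the weight with $V_{\lambda^\dagger}=V_\lambda^*\otimes\Lambda^n$. Thus $\lambda^\dagger(E)=-n-\lambda(E)$.
\item {\bf Dominant} means dominant integral for $\g$. Equivalently, $V_\lambda$ starts a BGG sequence.
\item $g_0$: the Euclidean metric. $D\xi$: the trace-free part of $\Lie_\xi g_0$, for a vector field $\xi$.
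\end{enumerate}

\section{Introduction}

\subsection{The problem}
On $\R^4$ the operator $\Delta^3:\E[1]\to\E[-5]$ commutes with all conformal vector fields. Graham \cite{Gr} proved that no curvature correction terms make it invariant on every conformal four-manifold. Multiplying by a density $f$ of weight $w$ gives a pairing
$$(f,s)\mapsto f\Delta^3s ,$$
whose correction terms are allowed to differentiate $f$. We will see that this pairing has a curved analogue if and only if $w\ne0,1$.

Kroeske \cite{Kr} constructs pairings on curved parabolic geometries for weights outside an excluded set. He ends by asking whether a pairing on the homogeneous model can fail to have a curved analogue. Ovsienko and Redou \cite{OR} had posed the existence problem for pairings of conformal densities. We decide the question for every pairing in conformal geometry.

\subsection{Earlier work}
Eastwood and Slov\'ak \cite{ES} found curved analogues of all linear operators except the longest ones in even dimensions. Among those, $\Delta^{n/2}$ has one \cite{GJMS}. Gover and Hirachi \cite{GH} excluded all higher powers of the Laplacian, and suspected that the other longest operators fail too.

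Clerc \cite{Cl} determined the flat pairings of two densities at all weights. Case, Lin and Yuan \cite{CLY} extended them to curved manifolds when $n$ is odd or the order is at most $n$. Case and Cieslak \cite{CC} constructed trilinear families in the same range. Further curved pairings are the cup products of \cite{CD} and the quantizations of \cite{CSi}.

Bailey, Eastwood and Graham \cite{BEG} described scalar curvature invariants by lifting invariants of the linearized theory, in odd dimensions and for a range of weights in even ones. See \cite{Al} for operators on densities in odd dimensions, and \cite{GrH} for scalar invariants in even dimensions. None of these works gives a necessary and sufficient condition for a general pairing to extend.

\subsection{The main results}
A {\bf pairing} is an $r$-linear differential operator
$$B:\Gamma(V_{\lambda_1})\times\dots\times\Gamma(V_{\lambda_r})\to\Gamma(V_\mu),\qquad r\ge0 .$$
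We put $\lambda_0=\mu^\dagger$. A pairing on $\R^n$ is {\bf flat} if it commutes with $\g$. A pairing is {\bf natural} if it is given by a universal polynomial formula in the curvature, the sections and their covariant derivatives, and does not depend on the metric chosen in the conformal class. For $r=0$ natural pairings are conformally invariant tensors. A {\bf curved analogue} of a flat pairing is a natural pairing that restricts to it.

Write a conformal structure on $\R^n$ as $[g_0e^h]$, with $h$ a trace-free symmetric endomorphism. Identify its bundles with the flat ones by means of the frame $e^{-h/2}\partial_a$. A natural pairing then has a Taylor series $B_0+B_1+\cdots$ in $h$. Let $\N^p$ be the space of natural pairings whose series starts in degree $p$ or later. Let $\mathcal P_p$ be the space of flat pairings $I(h_1,\dots,h_p;s_1,\dots,s_r)$ that are symmetric in the $h_i$ and vanish when $h_1=D\xi$. These are the invariants of the linearized theory of degree $p$ in the curvature. In particular, $\mathcal P_0$ is the space of flat pairings. Taking the leading term gives an injection $\N^p/\N^{p+1}\to\mathcal P_p$.

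\begin{theorem}[Main result 1]\label{one}
The map $\N^p/\N^{p+1}\to\mathcal P_p$ is an isomorphism, except possibly when $p=0$, $n$ is even and all of $\lambda_0,\dots,\lambda_r$ are dominant.
\end{theorem}

Suppose now that $n$ is even and all $\lambda_j$ are dominant. Let $\F_j\subset\Gamma(V_{\lambda_j})$ be the finite dimensional kernel of the first BGG operator on $\R^n$, and let $\F=\F_0\otimes\dots\otimes\F_r$. A flat pairing $B$ is equivalent to the invariant functional
$$\B(s_0,\dots,s_r)=\int\langle s_0,B(s_1,\dots,s_r)\rangle ,$$
which is defined as soon as one argument has compact support. Take $t=\sum v_0\otimes\dots\otimes v_r\in\F^\g$ and $k\ne l$, and multiply $v_k$ and $v_l$ by functions $u$ and $u'$. The result is an invariant functional of $u$ and $u'$, so
\begin{equation}\label{res}
\sum\B(v_0,\dots,uv_k,\dots,u'v_l,\dots,v_r)=b_{kl}(t)\int u\,\Delta^{n/2}u' .
\end{equation}
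We extend $b_{kl}=b_{lk}$ to an invariant linear form on $\F$ and call it a {\bf residue} of $B$.

\begin{theorem}[Main result 2]\label{two}
Let $n$ be even and $\lambda_0,\dots,\lambda_r$ dominant. A flat pairing has a curved analogue if and only if its residues satisfy
\begin{equation}\label{crit}
\fbox{$\displaystyle\sum_{k\ne l}b_{kl}(v_0,\dots,\phi v_k,\dots,v_r)=0$}
\end{equation}
for each $l=0,\dots,r$, all $\phi\in\g$ and all $v_j\in\F_j$. Every family $(b_{kl})_{k<l}$ of invariant forms occurs as the family of residues of a flat pairing.
\end{theorem}

For bilinear pairings the condition can be solved completely.

\begin{corollary}\label{bil}
Let $r=2$. If $n$ is odd or some $\lambda_j$ is not dominant, then every flat pairing has a curved analogue. Otherwise those that have one form a subspace of codimension
$$\#\{j:\lambda_j\ne0\}\cdot\dim(\F_0\otimes\F_1\otimes\F_2)^\g .$$
\end{corollary}

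The third main result, Theorem~\ref{three}, counts natural pairings.

\subsection{Outline}
We add curvature correction terms one degree at a time. The obstruction in degree $p$ is a class in $H^1(\g_1,\cdot)$ with coefficients in polynomials of the linearized curvature. This class becomes trivial when arbitrary polynomials in $h$ are allowed (Section~\ref{curved}). The main work is to show that this enlargement of coefficients is injective on $H^1$, with one exception (Section~\ref{obs}). The exception is analysed in Section~\ref{exc}, and Section~\ref{count} contains the count.

Several ideas are borrowed. The action of the parabolic group on jets in normal form is that of \cite{BEG,FG}. Deformation order by order is the Noether procedure of field theory, see \cite{BBH}. Lemma~\ref{horr} adapts the method of Horrocks \cite{Ho}. Counting by an Euler characteristic and a cohomological correction was used for effective field theories in \cite{HLMM}.

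\section{Background}

\subsection{Generalized Verma modules}
Let $\mathcal O$ be the category of $\g$-modules that are direct sums of modules $U_\lambda$, and on which $E$ has finite dimensional eigenspaces with eigenvalues in finitely many sets $z-\mathbb N$. It is closed under tensor products and under the usual duality $W\mapsto W^\vee$, and these operations commute. Each object is a direct sum of modules of finite length, one for each central character. We call them its {\bf blocks}.

The generalized Verma module $M(\lambda)$ is the space of linear functionals on jets of sections of $V_\lambda$ at the origin. Its simple quotient is $L(\lambda)$, and we put $N(\lambda)=M(\lambda)^\vee$. With
$$Y=M(\lambda_1)\otimes\dots\otimes M(\lambda_r),$$
flat pairings are the elements of $\Hom_\p(U_\mu,Y)=H^0(\g_1,Y)_\mu$.

We write $H_k(W)=H_k(\g_{-1},W)$. The space $H^k(\g_1,W)_\mu$ is dual to $H_k(W^\vee)_\mu$. For $W'\in\mathcal O$, the module $W'\otimes N(\nu)$ is coinduced from the $\p_-$-module $W'\otimes U_\nu$. So Shapiro's lemma and Poincar\'e duality for $\g_{-1}$ give isomorphisms
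\begin{equation}\label{sym}
H_k(W\otimes N(\lambda))_{\nu^\dagger}\cong H^{n-k}(\g,\g_0;W\otimes N(\lambda)\otimes N(\nu))\cong H_k(W\otimes N(\nu))_{\lambda^\dagger},
\end{equation}
natural in $W\in\mathcal O$.

We use three known results. The letter $F$, with or without primes, always denotes a finite dimensional $\g$-module, and $S=\mathfrak U(\g_{-1})$.

\begin{description}
\item[(F1)] \cite{Ko,Le} An irreducible $F$ has a resolution $0\to M_n\to\dots\to M_0\to F\to0$. Each $M_i$ is a generalized Verma module, or a sum of two if $i=n/2$. This is a minimal free resolution over $S$, so $H_i(F)$ is the generating $\g_0$-module $U_i$ of $M_i$.
\end{description}
A weight occurring in some $U_i$ is {\bf regular} of {\bf position} $i$. Position $0$ means dominant, and we call position $n$ {\bf terminal}. The map $\dagger$ takes position $i$ for $F$ to position $n-i$ for $F^*$. In positions $0$ and $1$ one has $\lambda(E)\ge-1$, so
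\begin{equation}\label{low}
\lambda(E)\le 1-n\quad\text{in positions }n-1\text{ and }n .
\end{equation}
Let $Z_i=Z_i(F)$ be the image of $M_i$ in $M_{i-1}$. Then $H_k(Z_i)=U_{i+k}$. Since a free module stays free after tensoring with any $W$,
\begin{equation}\label{shift}
H_k(Z_i(F)\otimes W)\cong H_{k+i}(F\otimes W)\qquad(k\ge1).
\end{equation}

\begin{description}
\item[(F2)] \cite{BC,CIS} The module $Z_i$ is simple if $n$ is odd or $i>n/2$. If $n$ is even and $1\le i\le n/2$, then $Z_i$ has a submodule isomorphic to $Z_{n+1-i}$, and the quotient $C_i$ is the head of $M_i$.
\end{description}
Simple modules are self-dual. So $Z_i\cong Z_i^\vee$ for odd $n$. For even $n$ and $i=1,2$ there is a map $Z_i\to C_i\to Z_i^\vee$ whose kernel and cokernel are both $Z_{n+1-i}$. The long exact sequences give
\begin{equation}\label{hom}
\begin{array}{l}
H_k(Z_1^\vee)=U_{k+1},\text{ plus one copy of }U_n\text{ if $n$ is even and }k\le1;\\[2pt]
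H_k(Z_2^\vee)\text{ involves only positions}\ge k+2,\text{ and equals }U_{k+2}\text{ if }k\ge3 .
\end{array}
\end{equation}

\begin{description}
\item[(F3)] \cite{BG}, \cite[Chapters 7 and 10]{Hu} Let $F'$ be irreducible. On modules with the central character of $F'$, the functor $F\otimes-$ is a direct sum of translation equivalences and a remainder. There is one equivalence for each irreducible summand of $F\otimes F'$. The remainder is a direct summand of a sum of functors $F''\otimes T(-)$, where $T$ is a translation onto a wall. Such a $T$ is exact, kills $F'$, and takes a generalized Verma module to another one or to zero.
\end{description}

For $F=\g$, the map $M_1\to M_0$ is dual to $D$. We put $A=M_1$ and $K=Z_2(\g)$ in this case, so that
\begin{equation}\label{def}
0\to K\to A\to Z_1(\g)\to0 .
\end{equation}
Thus $A$ consists of the functionals on jets of $h$, and $K$ consists of those that vanish on all $D\xi$. The module $K$ is spanned by the derivatives of the linearized conformal curvature, and its $E$-eigenvalues are at most $-2$. We have
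$$\mathcal P_p=H^0(\g_1,\odot^pK\otimes Y)_\mu .$$

\subsection{Splitting operators}
Let $\lambda$ be dominant, and let $\F\cong L(\lambda)^*$ be the finite dimensional submodule of $\Gamma(V_\lambda)$. There are invariant differential operators $s\mapsto\tilde s\in C^\infty\otimes\F$ and $R$ such that
\begin{equation}\label{split}
\widetilde{uv}=u\otimes v+R(du\otimes v)\qquad(u\in C^\infty,\ v\in\F).
\end{equation}
This is the Casimir construction of \cite{CS}. Let $c$ be the Casimir eigenvalue of $\F$, and let $\Omega$ be the Casimir operator on $C^\infty\otimes\F$. The Casimir operator kills functions, so $\Omega-c$ is $d$ followed by an invariant bundle map. By Kostant's inequality, $c$ is not the eigenvalue of any composition factor of the kernel of $u\otimes v\mapsto uv$. Hence a polynomial $q(\Omega)$ with $q(c)=1$ kills that kernel, and we put $\widetilde{uv}=q(\Omega)(u\otimes v)$.

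The map $s\mapsto\tilde s(0)$ splits $\F$ off the $\p$-module of jets. Therefore
\begin{equation}\label{dec}
N(\lambda)\cong L(\lambda)\oplus Z_1(L(\lambda))^\vee\quad\text{as $\p_-$-modules.}
\end{equation}

\subsection{Local cohomology}
Let $\m$ be the augmentation ideal of the polynomial ring $S$. Let $\mathcal C$ be the category of $\p_-$-modules that are sums of modules $U_\lambda$. Its objects $S\otimes U$ are called {\bf free}, and they are projective.

The only non-empty proper $\g_0$-stable closed subsets of $\mathrm{Spec}\,S$ are the origin and the null cone. So a block is locally free off the null cone and has projective dimension at most one off the origin. If it is torsion-free, it is locally free off the origin.

\begin{lemma}\label{horr}
Let $W\in\mathcal O$ and $d=2$. If the blocks of $W$ are locally free off the origin, we may also take $d=1$. Then $H^i_\m(W)$ is a sum of finite dimensional $\g$-modules for $i\le n-d$. For $W'\in\mathcal C$ and $k\ge d$ there is an isomorphism
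$$H_k(W\otimes W')\cong\bigoplus_{i\le n-d}H_{k+i}\big(H^i_\m(W)\otimes W'\big),$$
natural in $W$ and $W'$.
\end{lemma}
\begin{proof}
We may assume that $W$ is a block. By local duality, $H^i_\m(W)$ is dual to $\mathrm{Ext}_S^{n-i}(W,S)$, which is supported at the origin when $n-i\ge d$. The elements of $\g_{-1}$ are ad-nilpotent, so the \v Cech complex computing local cohomology is a complex of $\g$-modules. Thus $H^i_\m(W)$ is a finite dimensional $\g$-module with the central character of $W$.

By (F1),
$$\mathrm{Ext}^k_{\mathcal C}(F,F')=H^k(\g_{-1},F^*\otimes F')^{\g_0}=0\qquad(k>0).$$
So in the derived category of $\mathcal C$ the truncation $\tau_{\le n-d}R\Gamma_\m W$ is naturally isomorphic to $\bigoplus_{i\le n-d}H^i_\m(W)[-i]$. Let $W^\circ$ be the cone of its canonical map to $W$. The complex $R\Gamma_\m W^\circ$ has cohomology only in degrees $>n-d$. Koszul homology is unchanged by $R\Gamma_\m$, and the Koszul complex has length $n$. Hence $H_k(W^\circ)=0$ for $k\ge d$.

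The minimal free resolution of $W^\circ$ therefore lies in homological degrees $<d$. Tensoring with $W'$ gives a free complex in the same degrees. So $H_k(W^\circ\otimes W')=0$ for $k\ge d$, and the long exact sequence proves the claim.
\end{proof}

Taking $W'=\C$ and a dominant $\lambda$, we recover local cohomology from homology:
\begin{equation}\label{rec}
H_{n-i}(W)_{\lambda^\dagger}\cong\big(H^i_\m(W)\otimes L(\lambda)\big)^\g\qquad(i\le n-d).
\end{equation}

Call $W$ {\bf reduced} if it has no non-zero finite dimensional submodule, that is, if $H^0_\m(W)=0$. Examples are the modules $Z_i^\vee$, and $N(\lambda)$ for non-dominant $\lambda$. If $W$ is reduced, so is $F\otimes W$.

\begin{lemma}\label{prod}
If $W_1$ and $W_2$ are reduced, then the blocks of $W_1\otimes W_2$ are locally free off the origin, and $H^i_\m(W_1\otimes W_2)=0$ for $i=0,1$.
\end{lemma}
\begin{proof}
We may assume that both modules have finite length. The Koszul homology of $W_1\otimes W_2$ at a closed point $x\ne0$ is $\mathrm{Tor}^S_*(W_1',W_2)$, where $W_1'$ is the pull-back of $W_1$ under $y\mapsto x-y$. The higher Tor modules are supported on the intersection of two distinct irreducible quadric cones, with vertices $x$ and $0$.

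Suppose they are not all zero, and localize at a minimal prime of their support. Its height $e$ is at least $2$. If the prime is not a vertex, both modules have projective dimension at most $1$. At a vertex we have $e=n$. There one module has projective dimension at most $1$, and the other, being reduced, at most $n-1$. In either case the tensor product of the minimal resolutions is a free complex of length at most $e$ whose higher homology has finite length. By the acyclicity lemma \cite{PS} this homology vanishes, a contradiction.

Applying Lemma~\ref{horr} to each factor gives $H_k(W_1\otimes W_2)=0$ for $k\ge n-1$. The second claim now follows from (\ref{rec}).
\end{proof}

\begin{lemma}\label{sing}
Let $W$ be a block with singular integral central character. In $\mathcal C$, it is a direct sum of a free module and of direct summands of modules $N(\sigma)$ with $\sigma$ not dominant.
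\end{lemma}
\begin{proof}
In the usual coordinates, a singular weight $\lambda+\rho$ can be regular for $\g_0$ only if its first coordinate is involved in the singularity. This fixes that coordinate up to sign. So there are at most two simple modules with this central character. The lowest is a generalized Verma module, hence free. Call the other one $L(\sigma)$, if it exists.

The $S$-torsion $W_t$ is a $\g$-submodule of $W$, all of whose composition factors are $L(\sigma)$. Simple modules have no self-extensions in $\mathcal O$, so $W_t$ is a sum of copies of $L(\sigma)$. The quotient $W/W_t$ is locally free off the origin, and no finite dimensional module has its central character. By Lemma~\ref{horr}, $H_1(W/W_t)=0$. Thus $W/W_t$ is free and splits off. If $W_t\ne0$, the same argument applied to $N(\sigma)$ shows that $L(\sigma)$ is a direct summand of $N(\sigma)$ in $\mathcal C$.
\end{proof}

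\section{The obstruction term}\label{obs}
For $W\in\mathcal C$ and $k\ge1$ define
$$O_k(W)=\mathrm{coker}\big(H_k(A^\vee\otimes W)\to H_k(K^\vee\otimes W)\big).$$
This is additive in $W$ and vanishes on free modules. For $W\in\mathcal O$, the space $O_1(W^\vee)_\mu$ is dual to the kernel of
$$H^1(\g_1,K\otimes W)_\mu\to H^1(\g_1,A\otimes W)_\mu .$$

\begin{proposition}\label{key}
Let $W=F\otimes N(\nu_1)\otimes\dots\otimes N(\nu_q)\otimes(K^\vee)^{\otimes a}$. Then $O_1(W)_{\nu_0^\dagger}=0$ unless $n$ is even, $a=0$ and $\nu_0,\dots,\nu_q$ are all dominant. In the latter case
$$\dim O_1(W)_{\nu_0^\dagger}\le(q+1)\dim\big(\g\otimes F\otimes L(\nu_0)\otimes\dots\otimes L(\nu_q)\big)^\g .$$
\end{proposition}

\begin{proof}
We proceed in five steps.

\emph{Step 1: finite dimensional modules.} We claim that $O_k(F)=0$ if $n$ is odd or $k\ge3$. We also claim that $O_k(F)$ involves only terminal weights, and that for dominant $\lambda$
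\begin{equation}\label{bound}
\dim O_k(F)_{\lambda^\dagger}\le\dim(\g\otimes F\otimes L(\lambda))^\g .
\end{equation}

Apply (F3) to the dual of (\ref{def}). Let $T$ be a translation onto a wall, so that $TZ_1(\g)=TM_0$. If this module is non-zero, then $TA\to TM_0$ is a surjection of generalized Verma modules, hence an isomorphism, and $TK=0$. So the translate of (\ref{def}) always has a vanishing outer term. The remainder in (F3) therefore contributes nothing to $O_k(F)$.

Each irreducible summand $F'$ of $F\otimes\g$ contributes the image of the connecting map
$$H_k(Z_2(F')^\vee)\to H_{k-1}(Z_1(F')^\vee).$$
By (\ref{hom}), this image is zero unless $n$ is even and $k\le2$, and then it is at most $U_n$. This proves the claims.

\emph{Step 2: reduced modules.} Let $W$ be reduced. By Lemma~\ref{horr} and Step 1,
$$O_k(W)=\bigoplus_{i\ge1}O_{k+i}(H^i_\m(W))=0\qquad(k\ge2).$$
By (\ref{rec}), the map $H^i_\m(A^\vee\otimes W)\to H^i_\m(K^\vee\otimes W)$ is then onto for $i\le n-2$. Let $G$ be its cokernel for $i=n-1$. By Lemma~\ref{prod} we may apply Lemma~\ref{horr} with $d=1$ to $A^\vee\otimes W$ and $K^\vee\otimes W$. It gives $O_1(W\otimes F)\cong H_n(G\otimes F)$ for every $F$. So $O_1(W)$ involves only terminal weights, and for dominant $\lambda$
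\begin{equation}\label{move}
O_1(W)_{\lambda^\dagger}\cong O_1(W\otimes L(\lambda))_{0^\dagger}.
\end{equation}

If $W$ is a tensor product of two reduced modules, Lemmas~\ref{horr} and~\ref{prod} give more:
\begin{equation}\label{twored}
O_1(W)=\bigoplus_{i\ge2}O_{1+i}(H^i_\m(W))=0 .
\end{equation}

\emph{Step 3: some $\nu_j$ is not dominant.} By (\ref{sym}) we may assume that $j=0$. Then $\nu_0^\dagger$ is not terminal. By (\ref{dec}), $W$ is a direct sum in $\mathcal C$ of tensor products of finite dimensional and reduced modules. Each such product is finite dimensional or reduced. Steps 1 and 2 give $O_1(W)_{\nu_0^\dagger}=0$.

\emph{Step 4: one reduced factor.} Let $W=F\otimes Z_i(F')^\vee$ with $i\in\{1,2\}$, and let $\lambda$ be dominant. We claim that $O_1(W)_{\lambda^\dagger}=0$ if $n$ is odd or $i=2$, and that in all cases
$$\dim O_1(W)_{\lambda^\dagger}\le\dim(\g\otimes F\otimes F'\otimes L(\lambda))^\g .$$
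By (\ref{move}) we may absorb $L(\lambda)$ into $F$ and take $\lambda=0$.

By (F3), $W$ is the sum of the modules $Z_i(F'')^\vee$, for the irreducible summands $F''$ of $F\otimes F'$, and of a remainder. The remainder is a summand of a sum of tensor products of finite dimensional modules with singular blocks. It contributes nothing, by Lemma~\ref{sing} and Step 3.

It remains to treat $Z_i^\vee=Z_i(F'')^\vee$. For even $n$, the map $Z_i\to Z_i^\vee$ has kernel and cokernel $Z_{n+1-i}$. The free resolution of this module involves only positions $n-1$ and $n$. By (\ref{low}), all $E$-eigenvalues of $H_*(K^\vee\otimes Z_{n+1-i})$ are at most $-2+(1-n)$, whereas $0^\dagger(E)=-n$. Hence
$$H_1(K^\vee\otimes Z_i)_{0^\dagger}\to H_1(K^\vee\otimes Z_i^\vee)_{0^\dagger}$$
is an isomorphism. For odd $n$ this is clear from (F2). So $O_1(Z_i^\vee)_{0^\dagger}$ is a quotient of $O_1(Z_i)_{0^\dagger}$, which is $O_{1+i}(F'')_{0^\dagger}$ by (\ref{shift}). The claim follows from Step 1.

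\emph{Step 5: all $\nu_j$ are dominant.} Decompose $W$ by (\ref{dec}). Summands with two or more reduced factors contribute nothing, by (\ref{twored}). If $a\ge1$, any remaining summand has $K^\vee=Z_2(\g)^\vee$ as its only reduced factor, and Step 4 shows that it contributes nothing. If $a=0$, there remain one finite dimensional summand and $q$ summands with a single factor $Z_1(L(\nu_j))^\vee$. Steps 1 and 4 give the stated bound, and give zero for odd $n$.
\end{proof}

\section{Curved pairings}\label{curved}

\subsection{Algebraic description}
A point of the conformal Cartan bundle is a conformal (spin) frame together with the $1$-jet of a metric in the class for which the frame is orthonormal. Fix such a point. There is a unique infinite jet of a metric in the class that has the given $1$-jet and has determinant one in the geodesic coordinates of the frame. Existence is proved in \cite[Theorem 5.1]{LP}. The same induction gives uniqueness, since its step in degree $k\ge2$ inverts the operator $|x|^2\sum\partial_a^2+(n-2)k(k-1)$ on homogeneous polynomials. In these coordinates the metric is $g_0e^h$, where $h$ lies in the linear space
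$$\mathcal S=\{h:\ \mathrm{tr}\,h=0,\ h_{ab}x^b=0\}.$$
Every jet in $\mathcal S$ occurs.

Consider the functions of a point of the Cartan bundle, a jet of conformal structure, and jets of sections $s_1,\dots,s_r$. Let $\M$ consist of those that are polynomial in the Taylor coefficients of this normal form $h$ and multilinear in the Taylor coefficients of the $s_j$. The passage to normal form is polynomial in the covariant derivatives of the curvature and of the sections. So $\p$ acts on $\M$ by moving the point along the fibre, and natural pairings are exactly the elements of $\Hom_\p(U_\mu,\M)$; compare \cite{BEG,FG}.

Now let $h$ be arbitrary. The metric $g_0e^h$ and the frame $e^{-h/2}\partial_a$ determine a point of the Cartan bundle over the origin. Evaluating there and expanding in $h$ gives a map
$$\iota:\M\to\prod_{p\ge0}\odot^pA\otimes Y .$$
Flat conformal maps act linearly on $h$, so $\p$ preserves each factor on the right. Let $\M^p$ be the set of $m\in\M$ for which $\iota(m)$ starts in degree $p$ or later.

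\begin{lemma}\label{gr}
The map $\iota$ commutes with $\g_0$. Let $\Upsilon^a$ be a basis of $\g_1$. There is a matrix $\zeta^a_b=\delta^a_b+O(h)$ of power series in $h(0)$ such that
\begin{equation}\label{equi}
\Upsilon^a\cdot\iota(m)=\sum_b\zeta^a_b\,\iota(\Upsilon^b\cdot m).
\end{equation}
Each $\M^p$ is a $\p$-submodule, and $\iota$ induces an isomorphism of $\p$-modules $\M^p/\M^{p+1}\cong\odot^pK\otimes Y$.
\end{lemma}
\begin{proof}
The first assertion is clear. The flat conformal map $\exp\Upsilon$ fixes the origin to first order, and it rescales $g_0$ by a factor whose differential there is given by $\Upsilon$. So it preserves the frame $e^{-h/2}\partial_a$ at the origin and changes the $1$-jet of the metric by that covector. The components of the covector in this frame are those of $e^{-h(0)/2}\Upsilon$. This proves (\ref{equi}). Since $\zeta$ is invertible, $\M^p$ is a submodule and the induced maps are equivariant.

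The passage to normal form is the identity on $\mathcal S$, sends conformally flat structures to $0$, and is effected by a change of coordinates. Its derivative at $h=0$ is therefore the projection onto $\mathcal S$ along the jets $D\xi$. So the linear terms of the coordinates on $\mathcal S$ form a basis of $K$. At $h=0$ the sections are unchanged. The last assertion follows.
\end{proof}

\subsection{Curvature correction terms}
\begin{proposition}\label{step}
Let $p\ge1$, and let $\hat B\in\M_\mu$ satisfy $\g_1\hat B\subset\M^p$. Exclude the case in which $p=1$, $n$ is even and all $\lambda_j$ are dominant. Then $\hat B$ can be changed by an element of $(\M^p)_\mu$ so that $\g_1\hat B\subset\M^{p+1}$.
\end{proposition}
\begin{proof}
The map $\Upsilon\mapsto\Upsilon\cdot\hat B\bmod\M^{p+1}$ is a cocycle. We have to show that its class in $H^1(\g_1,\odot^pK\otimes Y)_\mu$ vanishes. By (\ref{equi}), the cocycle is the coboundary of the degree $p$ component of $\iota(\hat B)$, which lies in $\odot^pA\otimes Y$. So the class is in the kernel of
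$$H^1(\g_1,\odot^pK\otimes Y)_\mu\to H^1(\g_1,\odot^pA\otimes Y)_\mu .$$
This map is a direct summand of the one induced by $K^{\otimes p}\to A^{\otimes p}$. The latter is a composite of $p$ maps, each of which replaces one factor $K$ by $A$.

If $p\ge2$, each of these maps has among its other factors a copy of $K$ or of $A$, and $A$ is a generalized Verma module with non-dominant weight. If $p=1$, then $n$ is odd or some $\lambda_j$ is not dominant. In all cases the maps are injective by Proposition~\ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{one}]
Lift a given element of $\mathcal P_p$ to $\hat B\in(\M^p)_\mu$. Then $\g_1\hat B\subset\M^{p+1}$. Apply Proposition~\ref{step} in degrees $p+1,p+2,\dots$. The $E$-eigenvalues of $\M^q$ have real part at most a constant minus $2q$. So after finitely many steps $\g_1\hat B=0$.
\end{proof}

\section{The exceptional case}\label{exc}
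Throughout this section $n$ is even. Until the proof of Corollary~\ref{bil}, all $\lambda_j$ are dominant.

\subsection{Reduction to first order}
Let $\Lie_\xi$ be the derivative of pull-back along the flow of a vector field $\xi$, with bundles identified by the frames $e^{-h/2}\partial_a$. It is $\xi^a\partial_a$ plus a term given by the $\g_0$-component of the Jacobian of $\xi$. It is a flat pairing of $\xi$ with a section. For a function $u$,
\begin{equation}\label{leib}
\Lie_{u\xi}s-u\Lie_\xi s\quad\text{and}\quad D(u\xi)-uD\xi\quad\text{are invariant algebraic expressions in }du .
\end{equation}
For a flat pairing $B$ put
$$\Theta_B(\xi,s_1,\dots,s_r)=\Lie_\xi B(s_1,\dots,s_r)-\sum_jB(s_1,\dots,\Lie_\xi s_j,\dots,s_r).$$
This is a flat pairing, and it vanishes for $\xi\in\g$.

\begin{lemma}\label{first}
$B$ has a curved analogue if and only if $\Theta_B(\xi,s)=I(D\xi,s)$ for some flat pairing $I$.
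\end{lemma}
\begin{proof}
Let $\hat B\in\M_\mu$ be any lift of $B$, and let $B_1$ be the linear term of $\iota(\hat B)$. On conformally flat structures $\hat B$ agrees with $B$. Apply this to the pull-back of $[g_0]$ under the flow of $\xi$ and differentiate. We obtain $B_1(D\xi,s)=\Theta_B(\xi,s)$.

If $\hat B$ is natural, then $B_1$ is a flat pairing by (\ref{equi}). Conversely, suppose that $I$ exists. Then $B_1-I\in(K\otimes Y)_\mu$, so we can change $\hat B$ by an element of $(\M^1)_\mu$ to achieve $B_1=I$. Now (\ref{equi}) gives $\g_1\hat B\subset\M^2$, and Proposition~\ref{step} applies in all further degrees.
\end{proof}

\subsection{Residues}
\begin{lemma}\label{resid}
\begin{enumerate}
\item[(a)] An invariant local bilinear functional of a one-form and a function is zero.
\item[(b)] $\B(s_0,\dots,s_r)=0$ if $s_j\in\F_j$ for all but one index $j$.
\item[(c)] Let $k\ne l$, and let $\tau$ be an invariant form on $\F$. There is a flat pairing with $b_{kl}=\tau$ whose other residues are zero and which vanishes whenever $s_k\in\F_k$.
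\end{enumerate}
\end{lemma}
\begin{proof}
(a) Such a functional is an invariant operator from functions to $(n-1)$-forms, that is, a homomorphism $M_{n-1}\to M_0$ for $F=\C$. By (F2), the composition factors of $M_0$ have positions $0$, $1$ and $n$. So the homomorphism is zero.

(b) The remaining argument $s_l$ is integrated against a section of $V_{\lambda_l^\dagger}$. These sections span a finite dimensional $\g$-module. It is zero, because $M(\lambda_l^\dagger)$ is simple and infinite dimensional by (F2).

(c) The bilinear operator
$$Q(u,u')=\Delta^{n/2}(uu')-u\Delta^{n/2}u'-u'\Delta^{n/2}u$$
from functions to $\E[-n]$ is invariant, and it vanishes if $u$ or $u'$ is constant. Apply it componentwise and define
$$\B(s_0,\dots,s_r)=-\frac12\int\tau\Big(Q(\tilde s_k,\tilde s_l)\otimes\bigotimes_{j\ne k,l}\tilde s_j\Big).$$
If $s_k\in\F_k$ or $s_l\in\F_l$, then $\tilde s_k$ or $\tilde s_l$ is constant and $\B$ vanishes. So all residues other than $b_{kl}$ are zero. To compute $b_{kl}$, insert (\ref{split}) into (\ref{res}). The terms containing $R$ vanish by (a). What remains is
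$$-\frac12\tau(t)\int Q(u,u')=\tau(t)\int u\,\Delta^{n/2}u' .\qedhere$$
\end{proof}

\subsection{Classification}
\begin{proof}[Proof of Theorem~\ref{two}]
The last assertion is Lemma~\ref{resid}(c).

Let $\mathcal T$ be the space of flat pairings $\Theta(\xi,s_1,\dots,s_r)$ with values in $V_\mu$ that vanish for $\xi\in\g$. Let $\mathcal T_0$ be the subspace of those of the form $I(D\xi,s)$ with $I$ flat. Then $\mathcal T=H^0(\g_1,Z_1(\g)\otimes Y)_\mu$, and $\mathcal T_0$ is the image of $H^0(\g_1,A\otimes Y)_\mu$. The long exact sequence of (\ref{def}) and Proposition~\ref{key} give
\begin{equation}\label{ub}
\dim\mathcal T/\mathcal T_0=\dim O_1(Y^\vee)_\mu\le(r+1)\dim(\g\otimes\F)^\g .
\end{equation}

The tangent bundle has dominant weight, and its space of solutions is $\g$. So each $\Theta\in\mathcal T$ has a residue $\beta_l(\Theta)$ for the pair of arguments $(\xi,s_l)$. It is an invariant form on $\g\otimes\F$. By Lemma~\ref{resid}(c), the map $\beta=(\beta_0,\dots,\beta_r)$ takes $\mathcal T$ onto a space of dimension $(r+1)\dim(\g\otimes\F)^\g$.

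For $\phi\in\g$, the tensor $D(u\phi)$ is algebraic in $du$ by (\ref{leib}). So $\beta$ vanishes on $\mathcal T_0$, by Lemma~\ref{resid}(a). Comparing with (\ref{ub}), we conclude that $\ker\beta=\mathcal T_0$. By Lemma~\ref{first}, $B$ has a curved analogue if and only if $\beta(\Theta_B)=0$.

It remains to compute $\beta_l(\Theta_B)$. After an integration by parts, the functional of $-\Theta_B$ is
$$\sum_{k=0}^r\B(s_0,\dots,\Lie_\xi s_k,\dots,s_r).$$
Take $\sum\phi\otimes v_0\otimes\dots\otimes v_r\in(\g\otimes\F)^\g$. Put $\xi=u\phi$, $s_l=u'v_l$, and $s_j=v_j$ for $j\ne l$. The term $k=l$ vanishes by Lemma~\ref{resid}(b). In the other terms, (\ref{leib}) and Lemma~\ref{resid}(a) allow us to replace $\Lie_{u\phi}v_k$ by $u\,(\phi v_k)$. By (\ref{res}), $-\beta_l(\Theta_B)$ and the left side of (\ref{crit}) therefore agree on $(\g\otimes\F)^\g$. Both are invariant forms, so they are equal.
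\end{proof}

\begin{proof}[Proof of Corollary~\ref{bil}]
The first assertion is part of Theorem~\ref{one}. For the second, let $T=(\F^*)^\g$ and write $\phi_k$ for the action of $\phi$ on the $k$-th factor. By Theorem~\ref{two}, the codimension is the rank of the system $\sum_{k\ne l}\phi_kb_{kl}=0$ on $T^3$.

Suppose that no $\lambda_j$ is zero. For dual bases $\phi^a,\phi_a$ of $\g$, the operator $\sum_a(\phi^a)_j(\phi_a)_k$ acts on $T$ by a scalar $\omega_{jk}$. This is because there are only three factors, so that the operator is a combination of their Casimir operators. The Casimir eigenvalues $\omega_{jj}$ are non-zero.

Apply a linear functional on $T$ to a solution. We obtain a symmetric $3\times3$ matrix $b$ with zero diagonal and $\omega b=0$. If its three off-diagonal entries are non-zero, then $b$ is invertible and $\omega=0$, which is false. If $b\neq0$ has a vanishing off-diagonal entry, we may assume that $b_{12}=0\ne b_{01}$. Then $\omega_{00}b_{01}=0$, which is false again. So there are no non-zero solutions, and the rank is $3\dim T$.

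If only $\lambda_0$ is zero, then $\phi_0=0$ and $\phi_2=-\phi_1$ on $T$. The system becomes $b_{01}=b_{02}$, $b_{12}=0$, and has rank $2\dim T$. If exactly two weights are zero, then $T=0$. If all three are zero, the system is trivial.
\end{proof}

\subsection{Examples}
\begin{enumerate}
\item The pairing $f\Delta^3s$ of the Introduction has weights $w$, $1$ and $1-w$. They are all dominant only for $w=0,1$, so a curved analogue exists for every other $w$. For $w=0$ or $1$, setting the argument of weight zero equal to $1$ in the functional would produce a curved analogue of $\Delta^3$.

\item Let $r=1$. By (F2), the longest operator of a BGG sequence is unique up to scale. By Lemma~\ref{resid}(c) its residue is non-zero. So (\ref{crit}) holds only for the de Rham sequence. This special case contains the theorems of \cite{Gr,GH} and confirms the suspicion voiced in \cite{GH}.

\item Let $w_0,w_1,w_2$ be positive integers with even sum that satisfy the triangle inequalities. For the corresponding densities $\dim\F^\g=1$. By \cite{Cl}, the invariant trilinear forms on the sphere have dimension three at these weights. So there are exactly three independent flat pairings $\E[w_1]\times\E[w_2]\to\E[-n-w_0]$, and no non-zero combination of them has a curved analogue. The smallest case is $\E[1]\times\E[1]\to\E[-6]$ in dimension four, of order eight.

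\item For $r\ge3$, residues can be non-zero without obstructing, even if no $\lambda_j$ is zero. Let $\F_1=\F_0^*$ and $\F_3=\F_2^*$. The functional $\int\langle\tilde s_0,\tilde s_1\rangle\Delta^{n/2}\langle\tilde s_2,\tilde s_3\rangle$ has $b_{01}=b_{23}=0$, and its other four residues are equal and non-zero. They satisfy (\ref{crit}), in agreement with the existence of the critical operator of \cite{GJMS}.
\end{enumerate}

\section{Counting natural pairings}\label{count}
Let $n\ge3$ and the weights be arbitrary again. Define
$$\chi_p=\sum_k(-1)^k\dim\big(\Lambda^k\g_{-1}\otimes\odot^pK\otimes Y\big)_\mu .$$
This is an explicit sum of tensor product multiplicities for $\g_0$, since (\ref{def}) determines the character of $K$. If $\lambda_j$ is regular, let $i_j$ be its position and $F_j$ the module in whose resolution it occurs. The symbol $\binom{r-1}{a}$ denotes the coefficient of $t^a$ in the power series $(1+t)^{r-1}$.

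\begin{theorem}[Main result 3]\label{three}
Let $e$ be the number of non-dominant weights among $\lambda_0,\dots,\lambda_r$. Suppose that $p+e\ge3$, or that $r=0$ and $V_\mu=\E[-n]$. If all $\lambda_j$ are regular, then
$$\dim\N^p/\N^{p+1}=\chi_p+\binom{r-1}{n-1-2p-\sum_ji_j}\dim\big(\odot^p\g\otimes F_0\otimes\dots\otimes F_r\big)^\g .$$
Otherwise $\dim\N^p/\N^{p+1}=\chi_p$.
\end{theorem}
\begin{proof}
Put $W=\odot^pK^\vee\otimes Y^\vee$. By Theorem~\ref{one}, the dimension in question is
\begin{equation}\label{euler}
\dim H_0(W)_\mu=\chi_p+\sum_{k\ge1}(-1)^{k-1}\dim H_k(W)_\mu .
\end{equation}
(The exception in that theorem arises here only for $r=p=0$ and $V_\mu=\E[-n]$, where $\mathcal P_0=0$.)

Suppose that $p+e\ge3$. We first find the local cohomology of the factors. Let $\nu$ be dominant and $i\le n-2$. By (\ref{rec}) and (\ref{sym}),
$$(H^i_\m(N(\lambda))\otimes L(\nu))^\g\cong H_{n-i}(N(\nu))_{\lambda^\dagger}.$$
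By (\ref{dec}) and (\ref{hom}), $H_k(N(\nu))=U_k\oplus U_{k+1}$ for $k\ge2$. Hence $H^i_\m(N(\lambda_j))=F_j$ if $\lambda_j$ is regular and $i\in\{i_j,i_j+1\}$, and it is zero otherwise. Similarly, for $i\le n-3$, the module $H^i_\m(K^\vee)$ is $\g$ if $i=2$ and zero otherwise.

By (\ref{sym}) we may assume that $\lambda_0$ is not dominant, unless $e=0$. Then $(K^\vee)^{\otimes p}\otimes Y^\vee$ has at least two reduced factors, and at least three if $\mu$ is terminal.

For $k\ge2$, Lemma~\ref{horr} allows us to replace each factor by $\bigoplus_{i\le n-2}H^i_\m[-i]$ when computing the $\mu$-component of $H_k$. The same is true for $k=1$. To see this, first apply the lemma with $d=1$ to a product $W_1\otimes W_2$ of two reduced factors. The term $H^{n-1}_\m(W_1\otimes W_2)$ contributes only terminal weights, and it contributes nothing if there is a third reduced factor. In lower degrees, (\ref{rec}) and the case $k\ge2$ show that the local cohomology of $W_1\otimes W_2$ is the tensor product of that of the factors. For degree reasons, $H^{n-2}_\m(K^\vee)$ never contributes.

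These identifications are induced by the canonical maps $H^i_\m[-i]\to W_j$, so they commute with permutations of the factors. As $H^2_\m(K^\vee)$ lies in even degree, we obtain for $k\ge1$
$$H_k(W)_\mu\cong\bigoplus_{J\subset\{1,\dots,r\}}H_{k+2p+i_1+\dots+i_r+|J|}\big(\odot^p\g\otimes F_1\otimes\dots\otimes F_r\big)_\mu$$
if all weights are regular, and zero otherwise. The weight $\mu$ has position $n-i_0$ for $F_0^*$. The formula now follows from (F1), (\ref{euler}) and the identity $\sum_{j\ge0}(-1)^j\binom r{a-j}=\binom{r-1}a$.

Finally let $r=0$ and $\mu=0^\dagger$. For $p=0$ the formula follows from (F1). For $p=1$ both sides vanish, since $H_*(K^\vee)$ involves only weights of the resolution of $\g$. For $p\ge2$, the eigenvalue estimate of Step 4 in Proposition~\ref{key} shows that $K^{\otimes p}\to(K^\vee)^{\otimes p}$ induces isomorphisms on $H_k(\cdot)_{0^\dagger}$. By (\ref{shift}), $H_k(W)_\mu\cong H_{k+2p}(\odot^p\g)_\mu$ for $k\ge1$, as before.
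\end{proof}

For $g\in SO(n)$, the character of $K$, graded by $q^{-E}$, is
$$\kappa(q,g)=\frac{\mathrm{tr}_{\odot^2_0}(g)-q^{-1}\,\mathrm{tr}\,g}{\det(1-qg)}+(q+q^{-1})\,\mathrm{tr}\,g+1+\mathrm{tr}_{\Lambda^2}(g).$$
Summing Theorem~\ref{three} over $p$ gives the following count.

\begin{corollary}
The number of linearly independent scalar conformal invariants of weight $-n$ on oriented $n$-manifolds is
$$[q^n]\int_{SO(n)}\det(1-qg)\exp\Big(\sum_{j\ge1}\frac{\kappa(q^j,g^j)}{j}\Big)dg\;-\;(-1)^n\sum_{0\le2p<n}\dim(\odot^p\g)^\g ,$$
where $dg$ is the normalized Haar measure.
\end{corollary}

\subsubsection*{Example}
For $n=4$ the formula gives $3-1=2$. The two invariants are the squared norms of the two halves of the Weyl tensor. For $n=6$ and $p=2$ one finds $\chi_2=3-2+1$, and the correction is $-1$. This leaves a single invariant with quadratic leading term, the one found by Fefferman and Graham \cite{FG}.

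\section{Outlook}
\begin{enumerate}
\item Theorems~\ref{one} and~\ref{two} identify $\N^p/\N^{p+1}$ with an explicit space of flat pairings in every case. Apart from the scalar invariants of weight $-n$, we have not evaluated its dimension when $p+e\le2$.
\item The argument of Section~\ref{curved} suggests a similar approach to other parabolic geometries. Lemmas~\ref{horr} and~\ref{prod}, however, use the fact that the Levi subgroup has only three orbits on $\g_1$. We do not know whether the first order obstruction is the only one in CR or almost Grassmannian geometry.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{Al} S.~Alexakis, {\em On conformally invariant differential operators in odd dimensions}, Proc. Natl. Acad. Sci. USA {\bf 100} (2003), 4409--4410.
\bibitem{BEG} T.~N.~Bailey, M.~G.~Eastwood and C.~R.~Graham, {\em Invariant theory for conformal and CR geometry}, Ann. of Math. {\bf 139} (1994), 491--552.
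\bibitem{BBH} G.~Barnich, F.~Brandt and M.~Henneaux, {\em Local BRST cohomology in gauge theories}, Phys. Rep. {\bf 338} (2000), 439--569.
\bibitem{BG} J.~N.~Bernstein and S.~I.~Gelfand, {\em Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. {\bf 41} (1980), 245--285.
\bibitem{BC} B.~D.~Boe and D.~H.~Collingwood, {\em A comparison theory for the structure of induced representations I, II}, J. Algebra {\bf 94} (1985), 511--545; Math. Z. {\bf 190} (1985), 1--11.
\bibitem{CD} D.~M.~J.~Calderbank and T.~Diemer, {\em Differential invariants and curved Bernstein--Gelfand--Gelfand sequences}, J. Reine Angew. Math. {\bf 537} (2001), 67--103.
\bibitem{CSi} A.~\v Cap and J.~\v Silhan, {\em Equivariant quantizations for AHS-structures}, Adv. Math. {\bf 224} (2010), 1717--1734.
\bibitem{CS} A.~\v Cap and V.~Sou\v cek, {\em Curved Casimir operators and the BGG machinery}, SIGMA {\bf 3} (2007), 111.
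\bibitem{CC} J.~S.~Case and O.~Cieslak, {\em A general construction of conformally covariant tridifferential operators}, arXiv:2511.10402.
\bibitem{CLY} J.~S.~Case, Y.-J.~Lin and W.~Yuan, {\em Curved versions of the Ovsienko--Redou operators}, arXiv:2206.02476.
\bibitem{Cl} J.-L.~Clerc, {\em Singular conformally invariant trilinear forms I, II}, arXiv:1411.3610 and arXiv:1507.01470.
\bibitem{CIS} D.~H.~Collingwood, R.~S.~Irving and B.~Shelton, {\em Filtrations on generalized Verma modules for Hermitian symmetric pairs}, J. Reine Angew. Math. {\bf 383} (1988), 54--86.
\bibitem{ES} M.~G.~Eastwood and J.~Slov\'ak, {\em Semiholonomic Verma modules}, J. Algebra {\bf 197} (1997), 424--448.
\bibitem{FG} C.~Fefferman and C.~R.~Graham, {\em The Ambient Metric}, Annals of Mathematics Studies {\bf 178}, Princeton University Press, 2012.
\bibitem{GH} A.~R.~Gover and K.~Hirachi, {\em Conformally invariant powers of the Laplacian---a complete nonexistence theorem}, J. Amer. Math. Soc. {\bf 17} (2004), 389--405.
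\bibitem{Gr} C.~R.~Graham, {\em Conformally invariant powers of the Laplacian II: nonexistence}, J. London Math. Soc. {\bf 46} (1992), 566--576.
\bibitem{GrH} C.~R.~Graham and K.~Hirachi, {\em Inhomogeneous ambient metrics}, IMA Vol. Math. Appl. {\bf 144}, Springer, 2008, 403--420.
\bibitem{GJMS} C.~R.~Graham, R.~Jenne, L.~J.~Mason and G.~A.~J.~Sparling, {\em Conformally invariant powers of the Laplacian I: existence}, J. London Math. Soc. {\bf 46} (1992), 557--565.
\bibitem{HLMM} B.~Henning, X.~Lu, T.~Melia and H.~Murayama, {\em Operator bases, $S$-matrices, and their partition functions}, J. High Energy Phys. (2017), no.~10, 199.
\bibitem{Ho} G.~Horrocks, {\em Vector bundles on the punctured spectrum of a local ring}, Proc. London Math. Soc. {\bf 14} (1964), 689--713.
\bibitem{Hu} J.~E.~Humphreys, {\em Representations of Semisimple Lie Algebras in the BGG Category $\mathcal O$}, American Mathematical Society, 2008.
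\bibitem{Ko} B.~Kostant, {\em Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. {\bf 74} (1961), 329--387.
\bibitem{Kr} J.~Kroeske, {\em Invariant bilinear differential pairings on parabolic geometries}, PhD thesis, University of Adelaide, 2008, arXiv:0904.3311.
\bibitem{LP} J.~M.~Lee and T.~H.~Parker, {\em The Yamabe problem}, Bull. Amer. Math. Soc. {\bf 17} (1987), 37--91.
\bibitem{Le} J.~Lepowsky, {\em A generalization of the Bernstein--Gelfand--Gelfand resolution}, J. Algebra {\bf 49} (1977), 496--511.
\bibitem{OR} V.~Ovsienko and P.~Redou, {\em Conformally invariant differential operators on tensor densities}, arXiv:math/0104232.
\bibitem{PS} C.~Peskine and L.~Szpiro, {\em Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES {\bf 42} (1973), 47--119.
\end{thebibliography}
\end{document}
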